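\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{Thm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\CO}{\mathcal O}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\pg}{\mathrm{p_g}}

\title{A short solution of the Severi problem in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Christ, He, and Tyomkin that, over any
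algebraically closed field, the integral plane curves of given degree and
geometric genus form an irreducible family. The argument rests on one Euler
characteristic inequality for curves that split off a line. It uses neither
tropical geometry nor deformations of tacnodes, and it reproves Zariski's
theorem in all characteristics along the way.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be an algebraically closed field of any characteristic. The reduced
plane curves over $K$ of degree $d$ and geometric genus $g$ form the
\emph{Severi variety} $V_{g,d}\subseteq|\CO_{\PP^2}(d)|$, and the irreducible
curves among them form an open subset $V^\irr_{g,d}$. The purpose of this paper
is to give a simple proof that $V^\irr_{g,d}$ is irreducible.

Severi stated this result in 1921 \cite{Sev21}, with the irreducibility of the
moduli space of curves as the intended application, but his argument was
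incomplete. In 1982, Zariski \cite{Zar82} showed in characteristic zero that
$\dim V_{g,d}\le 3d+g-1$, and that a family attaining this bound consists
generically of nodal curves. Four years later, Harris \cite{Har86} proved
irreducibility in characteristic zero; see also \cite{Ran86}. He relied on a
version of Zariski's theorem with tangency conditions and on the deformation
spaces of tacnodes. A later proof by Zahariuc \cite{Zah17}, over $\mathbb C$,
degenerates the plane and uses relative stable maps.

In positive characteristic, the dimension bound was obtained by Tyomkin
\cite{Tyo13}, and irreducibility by Christ, He, and Tyomkin \cite{CHT23}. The
latter proof takes the bound as an input, develops a theory of tropicalization
for one-parameter families, and then follows floor decomposed curves across
walls of a tropical moduli space. In \cite{CHT25}, the same authors gave a
second tropical proof, which also covers many toric surfaces.

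\subsection{The main result}
We prove the main theorem of \cite{CHT23}.

\begin{Thm}
For all integers $d\ge1$ and $0\le g\le\binom{d-1}{2}$, the variety
$V^\irr_{g,d}$ over $K$ is non-empty and irreducible, and its dimension is
$3d+g-1$.
\end{Thm}

Both parts of Zariski's theorem come out of the proof
(Corollaries~\ref{cor:bound} and~\ref{cor:nodal}). No result of
\cite{Tyo13,CHT23,CHT25} is used, and neither is the case of characteristic
zero or the irreducibility of $\CM_g$. Apart from textbook algebraic geometry,
we quote only general facts about stable maps: stable reduction, the existence
of their moduli space, and their basic deformation theory.

\subsection{The idea of the proof and its sources}
Fix a line $L$, and consider a family of curves of degree $d$ and genus $g$ that
all cut out the same divisor on $L$. The curves in its closure that contain $L$
form a hyperplane section. Let $L\cup R$ be the support of one of them, and let
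$b$ be the number of new points in which $R$ meets $L$. We approach this curve
in a one-parameter family, normalize the total space, and compute the Euler
characteristic of the special fiber. The outcome is the inequality
\begin{equation}\label{eq:intro}
2\deg R+\pg(R)-1+b\;\le\;2d+g-2 .
\end{equation}
By induction on the degree, the left-hand side bounds the number of parameters
of $R$. So our family has dimension at most $2d+g-1$, and Zariski's bound
follows.

If the family has dimension exactly $2d+g-1$, then \eqref{eq:intro} is an
equality for some limit. This forces the special fiber to be a \emph{nodal}
curve that maps \emph{birationally} onto its image. Keeping one node of the
source is a single equation on the space of maps. Therefore the genus drops in
codimension one, however singular the image may be. By iteration we arrive at a
union of $d$ lines, where an elementary argument with graphs finishes the proof.

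The plan of degenerating to lines is Severi's. Lowering the genus one step at a
time by splitting off a line is Harris' idea, and the count behind
\eqref{eq:intro} is modeled on the analysis of hyperplane sections in
\cite{Har86,CH98} and, for stable maps, in \cite{Vak00}. These works are the
closest to ours. In them, however, the dimension bounds are proved beforehand by
tangent space arguments that need characteristic zero. The contribution here is
to notice that the count itself proves the bounds, and that its equality case
supplies all one has to know about the limit. We never have to describe the
singularities of a general curve with prescribed tangencies, which can be
pathological in positive characteristic \cite{Tyo13}. The limits we use are the
branchvarieties of Alexeev and Knutson \cite{AK10}. The final step is not new:
it is the argument of \cite{Tyo07} and \cite[\S7]{CHT23}, shortened by working
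with maps in place of curves with marked nodes.

\subsection{The structure of the paper}
Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:line}
contains the inequality \eqref{eq:intro} and the dimension bound. The
degeneration to lines is carried out in Section~\ref{sec:degen}, and the Main
Theorem is deduced in Section~\ref{sec:main}.

\section{Severi varieties and spaces of maps}\label{sec:prelim}

Set $P_d:=|\CO_{\PP^2}(d)|$. Points are $K$-points, subvarieties are locally
closed, and \emph{nodal} means reduced with at worst nodes. For a reduced
projective curve $X$ with normalization $\nu\colon X^\nu\to X$, put
\[
\pg(X):=1-\chi(\CO_{X^\nu}),\qquad
\delta(X):=\dim_K(\nu_*\CO_{X^\nu}/\CO_X).
\]
Then $\pg-1$ is additive over irreducible components, and
\begin{equation}\label{eq:chi}
1-\chi(\CO_X)=\pg(X)+\delta(X).
\end{equation}
A reduced plane curve of degree $d$ has $\pg\ge1-d$. It is convenient to allow
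the empty curve, which has degree $0$ and $\pg=1$.

\subsection{One-parameter degenerations}
Let $W\subseteq P_d$ be an irreducible subvariety consisting of reduced curves.
The normalization of its geometric generic member is smooth, and is defined over
a finite, possibly inseparable, extension of $K(W)$. Spreading it out, we obtain
a smooth projective family of normalizations over an irreducible variety
dominating $W$. Hence $\pg$ is constant on a dense open subset of $W$. By
Noetherian induction, the sets $V_{g,d}$ are constructible.

\begin{defn}
Let $W\subseteq V_{g,d}$ be an irreducible subvariety, and let
$C_0\in\overline W$. A \emph{degeneration of $W$ to $C_0$} is a family of plane
curves $\cC=(C_t)_{t\in T}\subset\PP^2\times T$ over a smooth connected pointed
curve $(T,0)$, with fiber $C_0$ over $0$, such that the fibers $X_t$ of the
normalization $\cX$ of $\cC$ satisfy the following:
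\begin{enumerate}
\item for $t\ne0$, we have $C_t\in W$, and $X_t$ is the normalization of $C_t$;
\item $X_0$ is reduced.
\end{enumerate}
We write $f\colon\cX\to\PP^2$ and $f_t\colon X_t\to\PP^2$ for the natural maps.
\end{defn}

\begin{lem}\label{lem:limit}
A degeneration of $W$ to $C_0$ always exists. For any such degeneration, $f_0$
is finite, $f_{0*}[X_0]=C_0$, and $\chi(\CO_{X_0})=1-g$. If
$W\subseteq V^\irr_{g,d}$, then $X_0$ is connected.
\end{lem}

\begin{proof}
Choose $T\to\overline W$ sending $0$ to $C_0$ and $T\setminus\{0\}$ into $W$.
We are free to shrink $T$ around $0$ and to pass to finite covers. Thus we may
assume that the generic fiber of $\cX\to T$ is smooth with geometrically
connected components, and that (1) holds. Stable reduction for maps
\cite[Lemma~2.6]{AO01} says that, after a finite base change, each of these
components extends, along with its map to $\PP^2$, to a flat projective family
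of nodal curves over $T$. Let $\cY$ be the disjoint union of these families. It
is normal, and $\cY\to\cC$ is proper and birational, so this map factors through
$\cX$. Since $\cX$ is a normal surface, $\cY\to\cX$ is an isomorphism over the
complement of a finite set. Therefore $X_0$ is generically reduced. A Cartier
divisor on a normal surface has no embedded points, and (2) follows.

The map $\cX\to\cC$ is finite and birational, which gives the two claims about
$f_0$. The value of $\chi(\CO_{X_0})$ comes from the flatness of $\cX\to T$, and
the last claim is Zariski's connectedness theorem.
\end{proof}

If $C_0$ is reduced, then the lemma and \eqref{eq:chi} give
$\pg(C_0)=\pg(X_0)\le g$. So $\bigcup_{h\le g}V_{h,d}$ is closed in the open set
of reduced curves, and $V_{g,d}$ and $V_{g,d}^\irr$ are locally closed.

\subsection{Birational stable maps}
Let $d\ge1$ and $g\ge0$. In any characteristic, the stable maps to $\PP^2$ of
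degree $d$ and genus $g$ form a proper algebraic stack with a projective coarse
moduli scheme \cite[Theorem~2.8]{AO01}. On the open substack of finite maps
$f\colon X\to\PP^2$, the cycle $f_*[X]$ is the determinantal divisor of
$f_*\CO_X$, and so it defines a morphism to $P_d$ \cite[\S5.3]{MFK94}.

\begin{defn}
We denote by $M=M_{g,d}$ the open substack of finite maps $f\colon X\to\PP^2$
for which $f_*[X]$ is reduced. Here $X$ is a connected nodal curve of arithmetic
genus $g$. We let $\pi\colon M\to P_d$ be the morphism $f\mapsto f_*[X]$, and
$\Delta\subseteq M$ the closed subset where $X$ is singular.
\end{defn}

A map $f\in M$ is an isomorphism over a dense open subset of its image, so its
automorphism group scheme is trivial. Hence $M$ is a quasi-projective scheme.
The source of $f$ is obtained from the normalization of $C=\pi(f)$ by gluing
pairs of points that lie over singular points of $C$. Consequently, \emph{$\pi$
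has finite fibers and is injective on $M\setminus\Delta$}. By \eqref{eq:chi},
\begin{equation}\label{eq:images}
\pi(M\setminus\Delta)=V^\irr_{g,d},\qquad
\pi(\Delta)\subseteq\bigcup_{h<g}V_{h,d}.
\end{equation}

\begin{lem}\label{lem:def}
The scheme $M$ has the following properties.
\begin{enumerate}
\item Every irreducible component of $M$ has dimension at least $3d+g-1$.
\item If a component $M'$ meets $\Delta$, then $\dim(M'\cap\Delta)\ge3d+g-2$.
\item If $f\in M$ is unramified, then $M$ is smooth at $f$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Given a flat projective family of reduced curves over a smooth variety $B$,
every component through $f\colon X\to\PP^2$ of the scheme of maps from its
fibers to $\PP^2$ has dimension at least $\chi(f^*T_{\PP^2})+\dim B$
\cite[Theorem~II.1.7]{Kol96}. Apply this to a smooth chart of the stack of
connected nodal curves of genus $g$, which is smooth of dimension $3g-3$. The
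resulting bound for $M$ is $(3d+2-2g)+(3g-3)=3d+g-1$.

(2) Pick $f\in M'\cap\Delta$ and a node of its source. \'Etale locally at this
node, the universal curve is given by $uv=a$, where $a$ is a function on the base
vanishing at $f$; cf.\ \cite[\S1]{DM69}. The zero set of $a$ lies in $\Delta$,
so the claim follows from (1) and Krull's principal ideal theorem.

(3) Since $X$ is a local complete intersection and $f$ is unramified, the normal
sheaf $\CN_f$ is invertible, and the tangent space to $M$ at $f$ is
$H^0(X,\CN_f)$ \cite[III.2.1.7]{Ill71}. Adjunction gives
$\CN_f\cong\omega_X\otimes f^*\CO(3)$. As $f$ is finite and $X$ is reduced,
$h^1(\CN_f)=h^0(f^*\CO(-3))=0$. Thus $h^0(\CN_f)=3d+g-1$, and we conclude
by (1).
\end{proof}

\section{The dimension bound via splitting off a line}\label{sec:line}

Fix a line $L\subset\PP^2$. The \emph{trace} of a curve $C\not\supseteq L$ is
the divisor that it cuts out on $L$. Taking the trace is a morphism from an open
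subset of $P_d$ to $|\CO_L(d)|\cong\PP^d$. For a finite set $S\subset L$ and an
integer $b\ge0$, consider the constructible set
\[
V_{g,d}(S,b):=\{C\in V_{g,d}\mid C\text{ meets }L\setminus S
\text{ in exactly $b$ points}\}.
\]
The points are counted without multiplicity, and nothing is assumed about the
behavior of $C$ at them. This section is devoted to the following statement.

\begin{prop}\label{prop:split}
For all $d\ge0$ and all $g,S,b$, the following hold.
\begin{enumerate}
\item $\dim V_{g,d}(S,b)\le2d+g-1+b$.
\item If $d\ge1$, then every irreducible subvariety $W\subseteq V_{g,d}(S,0)$
of dimension $2d+g-1$ admits a degeneration in which $C_0$ is reduced and
contains $L$, and $X_0$ is nodal.
\end{enumerate}
\end{prop}

\begin{cor}\label{cor:bound}
We have $\dim V_{g,d}\le3d+g-1$. Moreover, every component of $M$ has dimension
$3d+g-1$, and $M\setminus\Delta$ is dense in $M$.
\end{cor}

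\begin{proof}
Given a component of $V_{g,d}$, choose $L$ not contained in its general member,
and apply (1) with $S=\emptyset$ and $b\le d$. This proves the bound. Since
$\pi$ has finite fibers, \eqref{eq:images} now gives $\dim M\le3d+g-1$ and
$\dim\Delta\le3d+g-2$. The rest follows from Lemma~\ref{lem:def}(1).
\end{proof}

For a possibly non-reduced curve $C_0\supseteq L$, we call the reduced union of
its components other than $L$ the \emph{residual curve} of $C_0$. It may be
empty. The next lemma is the heart of the paper.

\begin{lem}\label{lem:key}
Consider a degeneration of an irreducible subvariety $W\subseteq V_{g,d}(S,0)$
to a curve $C_0\supseteq L$, whose residual curve $R$ belongs to $V_{h,e}(S,b)$.
Then
\[
2e+h-1+b\;\le\;2d+g-2 .
\]
In the case of equality, $C_0$ is reduced and $X_0$ is nodal.
\end{lem}

\begin{proof}
For a reduced curve $Y$ with a finite map to $\PP^2$, set
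$w(Y):=2\deg Y+\pg(Y)-1$, where $\deg Y$ is the degree of the pullback of
$\CO(1)$. This quantity is additive over irreducible components, and is positive
on each of them. By Lemma~\ref{lem:limit} and \eqref{eq:chi},
\begin{equation}\label{eq:count}
2d+g-1=w(X_0)+\delta(X_0).
\end{equation}
We bound the two summands from below.

\smallskip
\noindent\emph{Claim 1: $w(X_0)\ge 2e+h$, and equality implies that $C_0$ is
reduced.}
Suppose that a component $Y$ of $X_0$ covers a component $\Gamma$ of $L+R$ with
degree $k$. Then $\deg Y=k\deg\Gamma$. Also $\pg(Y)\ge\pg(\Gamma)$, whether or
not the cover is separable \cite[IV.2.5.4]{Hart77}. Hence $w(Y)\ge w(\Gamma)$,
strictly so if $k>1$. Since every $\Gamma$ is covered,
\[
w(X_0)\ge w(L)+w(R)=1+(2e+h-1).
\]
Equality requires each $\Gamma$ to be covered by a single $Y$, with $k=1$. In
that case $C_0=f_{0*}[X_0]=L+R$.

\smallskip
\noindent\emph{Claim 2: $\delta(X_0)\ge b$, and equality implies that $X_0$ is
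nodal.}
Let $p$ be one of the $b$ points of $(R\cap L)\setminus S$. Choose a component
$Y$ of $X_0$ covering a component of $R$ through $p$, and a point $x\in Y$ over
$p$. The set $f^{-1}(L)$ is the support of a Cartier divisor on the surface
$\cX$, so it contains an irreducible curve $Y'$ through $x$. If $Y'$ were not
contained in $X_0$, then its dense subset $Y'\setminus X_0$ would be mapped into
$S$, because $C_t\cap L\subseteq S$ for $t\ne0$. This would give $p=f(x)\in S$,
which is false. So $Y'$ is a component of $X_0$. It covers $L$, and hence
$Y'\ne Y$.

We have found $b$ distinct points at which $X_0$ has at least two branches. At
a point with $r$ branches, the completed local ring is contained in the subring
of $K[[u]]^r$ of tuples with equal constant terms, and this subring has
codimension $r-1$. So a point with $r\ge2$ contributes at least $1$ to
$\delta(X_0)$. It contributes exactly $1$ only if $r=2$ and the two rings
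coincide, that is, only if it is a node. Any further singular point would also
contribute to $\delta(X_0)$, so Claim~2 holds.

\smallskip
Substituting the two claims in \eqref{eq:count} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
We use induction on $d$. For $d=0$ the only curve is the empty one, with $g=1$
and $b=0$, and (1) holds. Let $d\ge1$.

Let $W\subseteq V_{g,d}(S,0)$ be an irreducible subvariety with
$\dim W\ge2d+g-1$. Note that $2d+g-1\ge d>0$. Only finitely many effective
divisors of degree $d$ are supported on $S$, so all members of $W$ have the same
trace. A member of $\overline W$ then either has this trace or contains $L$.
Therefore
\[
Z:=\{C_0\in\overline W\mid C_0\supseteq L\}
\]
is cut out on $\overline W$ by the hyperplane of curves through a chosen point
of $L\setminus S$. In particular, $Z\ne\emptyset$ and $\dim Z\ge\dim W-1$.

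The residual curves of the members of $Z$ lie in finitely many sets
$V_{h,e}(S,b)$, all with $e<d$. A curve $C_0$ and its residual curve $R$ satisfy
the closed condition $C_0\le d(L+R)$, which for given $R$ leaves finitely many
possibilities for $C_0$. Hence some $C_0\in Z$ has its residual curve in a set
$V_{h,e}(S,b)$ of dimension at least $\dim Z$. Take a degeneration of $W$ to
this $C_0$. The induction hypothesis and Lemma~\ref{lem:key} yield
\[
2d+g-2\;\le\;\dim W-1\;\le\;\dim V_{h,e}(S,b)\;\le\;2e+h-1+b\;\le\;2d+g-2 .
\]
So equality holds throughout. The first equality proves (1) for the sets
$V_{g,d}(S,0)$, and the last one proves (2) by Lemma~\ref{lem:key}.

Now let $b$ be arbitrary. The traces of the members of $V_{g,d}(S,b)$ depend on
$b$ points of $L$ and on finitely many choices of multiplicities, so they form a
set of dimension at most $b$. The curves with a given trace lie in
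$V_{g,d}(S',0)$, where $S'$ is the support of the trace. We have just seen that
the latter set has dimension at most $2d+g-1$, and (1) follows.
\end{proof}

\section{Degeneration to a union of lines}\label{sec:degen}

We can now reprove the degeneration theorem \cite[Theorem~5.1]{CHT23}, and with
it the second half of Zariski's theorem.

\begin{thm}\label{thm:lines}
Let $d\ge1$, and let $V\subseteq V_{g,d}$ be an irreducible subvariety of
dimension $3d+g-1$. Then every sum of $d$ lines belongs to $\overline V$.
\end{thm}

\begin{cor}\label{cor:nodal}
A general member of such a subvariety $V$ is nodal.
\end{cor}

\begin{proof}
The nodal curves form an open subset of $P_d$, which meets $\overline V$ by the
theorem.
\end{proof}

We prove Theorem~\ref{thm:lines} by induction on $\dim V$. If $d=1$, then
$\overline V=P_1$, so assume that $d\ge2$. We may replace $V$ by a dense open
subset whenever convenient.

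\subsubsection*{Step 1: Reducible curves}
Suppose that the general member of $V$ is reducible. Then $V$ lies in the image
of the finite addition map $s\colon P_{d_1}\times P_{d_2}\to P_d$ for some
positive $d_1,d_2$ with sum $d$. The set $s^{-1}(V)$ is covered by finitely many
products $V_1\times V_2$, where $V_i$ is a component of $V_{g_i,d_i}$ and
$(g_1-1)+(g_2-1)=g-1$. By Corollary~\ref{cor:bound},
\[
\dim(V_1\times V_2)\le(3d_1+g_1-1)+(3d_2+g_2-1)=3d+g-1=\dim s^{-1}(V).
\]
So for one of these products equality holds and $s^{-1}(V)$ contains a dense
subset of it. Then $s(\overline V_1\times\overline V_2)\subseteq\overline V$.
Both dimensions $\dim V_i=3d_i+g_i-1$ are positive, hence smaller than $\dim V$,
and the induction hypothesis for $V_1$ and $V_2$ gives the result.

\subsubsection*{Step 2: A birational limit with singular source}
We may now assume that $V\subseteq V^\irr_{g,d}$. By
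Corollary~\ref{cor:bound}, $\overline V$ is a component of $\overline V_{g,d}$,
and we shrink $V$ so that it meets no other component. No member of $V$ contains
$L$, so the trace is a morphism $V\to\PP^d$. Let $W$ be an irreducible component
of a non-empty fiber, and let $S$ be the support of the corresponding divisor.
Then $W\subseteq V_{g,d}(S,0)$ and $\dim W\ge\dim V-d=2d+g-1$.

By Proposition~\ref{prop:split}, equality holds, and $W$ has a degeneration in
which $X_0$ is nodal and $C_0$ is a reduced curve containing $L$. The curve $X_0$
is connected of arithmetic genus $g$ by Lemma~\ref{lem:limit}, so the maps $f_t$
define a morphism $T\to M$. Since $d\ge2$, the curve $X_0$ is reducible, and
therefore singular. Thus $f_0\in\Delta$.

\subsubsection*{Step 3: Lowering the genus}
Let $M'$ be a component of $M$ containing the image of $T$. The irreducible set
$\pi(M')$ lies in $\overline V_{g,d}$, because $M\setminus\Delta$ is dense in
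$M$. It also meets $V$, and hence $\pi(M')\subseteq\overline V$. By
Lemma~\ref{lem:def}(2) and \eqref{eq:images}, the constructible set
\[
\pi(M'\cap\Delta)\subseteq\overline V\cap\bigcup_{h<g}V_{h,d}
\]
has dimension at least $3d+g-2$. In view of Corollary~\ref{cor:bound}, it
contains an irreducible subvariety $V'\subseteq V_{g-1,d}$ of dimension $3d+g-2$.
By the induction hypothesis, $\overline{V'}\subseteq\overline V$ contains every
sum of $d$ lines. \qed

\section{The proof of the Main Theorem}\label{sec:main}

Let $d\ge1$ and $0\le g\le\binom{d-1}{2}$. We prove a slightly stronger result.

\begin{thm}\label{thm:M}
The scheme $M=M_{g,d}$ is non-empty and irreducible.
\end{thm}

Granting this, $M\setminus\Delta$ is non-empty and irreducible of dimension
$3d+g-1$ by Corollary~\ref{cor:bound}. The morphism $\pi$ maps it bijectively
onto $V^\irr_{g,d}$, and the Main Theorem follows. \qed

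\medskip
Fix a nodal union of lines $A=L_1+\dots+L_d$. By a \emph{graph} we mean a simple
graph on the vertices $1,\dots,d$, viewed as a set of edges. Given a graph $G$,
let $f_G\colon X_G\to A\subset\PP^2$ be the partial normalization that keeps the
node $L_i\cap L_j$ if $ij\in G$, and separates its branches otherwise. The dual
graph of $X_G$ is $G$. So $f_G\in M$ exactly when $G$ is connected and has
$d-1+g$ edges, and we then call $G$ \emph{admissible}.

\begin{defn}
Let $i,j,k$ be distinct vertices with $ij,ik\in G$ and $jk\notin G$. Replacing
the edge $ik$ with $jk$ is called a \emph{slide} along $ij$.
\end{defn}

Slides are reversible and preserve admissibility. We need two facts about them,
whose proofs are deferred to the end of the section.

\begin{lem}\label{lem:graphs}
Any two admissible graphs are related by a sequence of slides.
\end{lem}

\begin{lem}\label{lem:conic}
If two admissible graphs $G$ and $G'$ differ by a slide, then some irreducible
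component of $M$ contains both $f_G$ and $f_{G'}$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:M}]
Admissible graphs exist because $d-1\le d-1+g\le\binom d2$. Hence
$M\ne\emptyset$. For admissible $G$, the map $f_G$ is unramified, so it lies on
only one component of $M$ by Lemma~\ref{lem:def}(3). By the two lemmas, this
component does not depend on $G$. It remains to find a map $f_G$ in an arbitrary
component $M'$.

By Corollary~\ref{cor:bound}, the set $\pi(M'\setminus\Delta)$ contains an
irreducible subvariety $V\subseteq V^\irr_{g,d}$ of dimension $3d+g-1$. By
Theorem~\ref{thm:lines} and Lemma~\ref{lem:limit}, there is a degeneration of
$V$ to $A$. The curve $X_0$ is reduced, and $f_0\colon X_0\to A$ is finite and
birational, so
\[
\CO_A\subseteq f_{0*}\CO_{X_0}\subseteq\nu_*\CO_{A^\nu}.
\]
The quotient $\nu_*\CO_{A^\nu}/\CO_A$ has length one at each node. Therefore
$f_0=f_G$ for some graph $G$, which is admissible because $X_0$ is connected of
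arithmetic genus $g$. We thus have a morphism $T\to M$, $t\mapsto f_t$. It sends
$T\setminus\{0\}$ into $M'$, since $\pi$ is injective on $M\setminus\Delta$.
Hence $f_G\in M'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:graphs}]
If the vertex $1$ is not adjacent to all the others, then by connectedness there
are edges $1i$ and $ik$ with $k\ne1$ and $1k\notin G$. Sliding $ik$ to $1k$
raises the valency of $1$. So it suffices to compare graphs that contain all the
edges $1k$. Such a graph is determined by its remaining $g$ edges, which form a
subset of the set $E$ of pairs in $\{2,\dots,d\}$.

Let $ik,jk\in E$, with $ik\in G$ and $jk\notin G$. Slide $1k$ to $jk$ along
$1j$, and then $ik$ to $1k$ along $1i$. The net effect is to replace $ik$ with
$jk$. Thus slides realize the action on $G$ of any transposition of two pairs in
$E$ that share a vertex. Any two pairs in $E$ are linked by a chain of such
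neighbors, so these transpositions generate the symmetric group of $E$. This
group is transitive on the subsets of size $g$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conic}]
After renumbering, $12\in G$, and $G'$ arises from $G$ by replacing $13$ with
$23$. Let $B$ be the variety of tuples $(Q;p_3,q_3,\dots,p_d,q_d)$, where $Q$ is
a conic, $p_k\ne q_k$ are smooth points of $Q$ spanning a line $\ell_k$, and the
curve $Q+\ell_3+\dots+\ell_d$ is nodal. It is open in a fiber power of the smooth
locus of the universal conic. Hence $B\to P_2$ is a smooth morphism, and its
fiber over a smooth conic $Q$ is open in the irreducible variety $Q^{2d-4}$. It
follows that $B$ is irreducible.

In the disjoint union of $Q,\ell_3,\dots,\ell_d$, glue
\begin{itemize}
\item $\ell_k$ to $Q$ at $p_k$ if $1k\in G$, and at $q_k$ if $2k\in G$;
\item $\ell_k$ to $\ell_m$ at their common point if $km\in G$ and $k,m\ge3$.
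\end{itemize}
Over $B$, this is a gluing along disjoint sections in the smooth locus. It
therefore produces a flat family of nodal curves with a map to $\PP^2$
\cite[Theorem~3.4]{Knu83}. Each member is a partial normalization of
$Q+\ell_3+\dots+\ell_d$.

At the point of $B$ given by $Q=L_1+L_2$, $p_k=L_1\cap L_k$, and
$q_k=L_2\cap L_k$, the member of the family is $f_G$. At the point obtained from
this one by interchanging $p_3$ and $q_3$, it is $f_{G'}$. Since $B$ is
connected, all the glued curves are connected of arithmetic genus $g$, as $X_G$
is. We obtain a morphism $B\to M$, whose image is irreducible and contains both
$f_G$ and $f_{G'}$.
\end{proof}

\end{document}
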